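\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Sph}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\underline{d}}
\newcommand{\ud}{\overline{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Multifractal analysis for random rational maps]{Multifractal analysis of the Lyapunov exponent and the equilibrium measure for arbitrary random rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C45, 37D35, 37F35, 37H12}
\thanks{{\it Keywords}: multifractal analysis, Lyapunov spectrum, random Julia sets, harmonic measure, geometric pressure}

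\begin{document}

\begin{abstract}
We determine the Lyapunov spectrum for iterations of rational maps chosen from a compact family by an arbitrary ergodic process. No expansion is assumed, and the critical orbits are unrestricted. In the same generality we prove the multifractal formalism for the fiberwise equilibrium measures. This covers the measure of maximal entropy of every rational map, and hence harmonic measure on every polynomial Julia set. Both spectra are given by the Legendre transform of one pressure function, which we construct from a random conformal iterated function system inside the Julia sets.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a conformal map and let $\mu$ be an invariant measure. Two numbers describe the behavior of this pair near a point $x$, namely the Lyapunov exponent and the local dimension
\[
\lim_{n\to\infty}\frac1n\log|(f^n)'(x)|
\qquad\text{and}\qquad
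\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.
\]
Even when they are constant almost everywhere, they usually take a whole interval of values on sets of measure zero. The multifractal formalism predicts that the Hausdorff dimensions of the level sets are given by a Legendre transform of the pressure. For uniformly expanding maps this was proved in \cite{CLP,Lo,PW,We}. The Lyapunov spectrum of a single rational map was found by Gelfert, Przytycki and Rams \cite{GPR} and, for exceptional maps, jointly with Rivera-Letelier \cite{GPRR}.

For random dynamics, the formalism has been established by using expansion and a symbolic coding. See \cite{Ki,MSU,Yu} for systems with finitely many branches. Arima \cite{Ar} obtained the Lyapunov spectrum, on a full-measure set of fibers independent of the exponent, for the random conformal graph directed Markov systems of Roy and Urba\'nski \cite{RU}, which have infinitely many branches. These results leave out the basic example $z^2+c_n$, with $(c_n)$ a bounded stationary sequence, as soon as the critical orbits can meet the Julia sets. In this paper we prove the formalism, for both exponents, for all random rational maps from a compact family.

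\subsection{Statement of the main theorems}
Distances, discs and norms of derivatives on the Riemann sphere $\Sph$ refer to the round metric of diameter $\pi$, and $\lambda$ is the normalized area. Let $\theta$ be an invertible, bimeasurable, ergodic measure-preserving map of a complete probability space $(\Omega,\mathcal F,\PP)$. Let $\cK$ be a set of rational maps of degree at least two which is compact in the topology of uniform convergence. A \emph{random rational map} is a measurable map $\omega\mapsto f_\omega\in\cK$. We make no further assumption. Put
\[
f^n_\omega:=f_{\theta^{n-1}\omega}\circ\dots\circ f_\omega,\qquad h:=\int\log\deg f_\omega\,d\PP .
\]
The Julia set $J_\omega$ is the set where $\{f^n_\omega\}_{n\ge1}$ is not normal. It is the support of the \emph{equilibrium measure}
\[
\mu_\omega:=\lim_{n\to\infty}(\deg f^n_\omega)^{-1}(f_\omega^n)^*\lambda
\]
(see \cite{Jo} and Section \ref{sec prelim}). If $\Omega$ is a point, this is the measure of maximal entropy. For polynomials it is the harmonic measure of the basin of infinity.

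Let $\underline\chi_\omega(x)$ and $\overline\chi_\omega(x)$ be the lower and upper limits of $\frac1n\log|(f_\omega^n)'(x)|$. Let $\ld_\omega(x)$ and $\ud_\omega(x)$ be the lower and upper limits of $\log\mu_\omega(B(x,r))/\log r$ as $r\to0$. The level sets are
\begin{align*}
L_\omega(\beta)&:=\{x\in J_\omega:\underline\chi_\omega(x)=\overline\chi_\omega(x)=\beta\},\\
K_\omega(\alpha_1,\alpha_2)&:=\{x\in J_\omega:\ld_\omega(x)=\alpha_1,\ \ud_\omega(x)=\alpha_2\},\qquad K_\omega(\alpha):=K_\omega(\alpha,\alpha).
\end{align*}
Our first theorem provides the pressure. For $t\in\R$, $U\subset\Sph$ and $y\in\Sph$ define
\[
Z^\omega_n(t,U,y):=\sum_{x\in U,\ f^n_\omega(x)=y}|(f^n_\omega)'(x)|^{-t}.
\]

\begin{thm}\label{thm pressure}
There are a convex non-increasing Lipschitz function $p:\R\to\R$, with $p(0)=h$ and $p(2)\le0$, and a set $\Omega_0$ of full measure with the following property. For each $\omega\in\Omega_0$ there are a finite set $\Sigma_\omega\subset\Sph$ and a set $Y_\omega\subset\Sph$ of Hausdorff dimension zero such that
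\[
\lim_{n\to\infty}\frac1n\log Z_n^\omega(t,U,y)=p(t)
\]
for all $t\in\R$, all $y\notin Y_\omega$ and all open sets $U$ meeting $J_\omega$, provided that $t\ge0$ or $\overline U\cap\Sigma_\omega=\emptyset$. The cardinality of $\Sigma_\omega$ is bounded in terms of $\cK$.
\end{thm}

We set $\beta_-:=-\lim_{t\to+\infty}p(t)/t$, $\beta_+:=-\lim_{t\to-\infty}p(t)/t$, $I:=[\beta_-,\beta_+]$ and
\[
F(\beta):=\frac1\beta\inf_{t\in\R}\{p(t)+t\beta\}\quad(\beta>0),\qquad \delta:=\min\{t\in\R:p(t)\le0\}.
\]

\begin{thm}\label{thm main}
For every random rational map and every $\omega\in\Omega_0$ the following hold.
\begin{itemize}
\item[(1)] For all $\beta>0$ we have $L_\omega(\beta)\subset K_\omega(h/\beta)$. If $\beta\in I$, then both sets are non-empty and
\[
\dim_H L_\omega(\beta)=\dim_H K_\omega(h/\beta)=F(\beta).
\]
If $\beta\notin I$, then both are contained in the finite set $\Sigma_\omega$.
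\item[(2)] For all $0<\beta_1\le\beta_2$ in $I$,
\[
\dim_H K_\omega(h/\beta_2,h/\beta_1)=\min\{F(\beta_1),F(\beta_2)\}.
\]
\item[(3)] (Bowen's formula) We have
\[
\dim_H\{x:\overline\chi_\omega(x)>0\}=\dim_H\{x:\ld_\omega(x)<\infty\}=\delta .
\]
If $\beta_->0$, then $\dim_HJ_\omega=\delta$. If $\beta_-=0$, then $\dim_HL_\omega(0)\ge\delta$.
\end{itemize}
\end{thm}

The pressure also determines the $L^q$-spectrum. Let $\Theta_\omega(q,U,r)$ be the supremum of $\sum_i\mu_\omega(B(x_i,r))^q$ over all families of pairwise disjoint discs of radius $r$ with centers in $U\cap J_\omega$. Put
\[
T(q):=\inf\{t\in\R:p(t)\le qh\}\in(-\infty,+\infty].
\]

\begin{thm}\label{thm Lq}
Let $\omega\in\Omega_0$ and $q\in\R$, and assume that $q\ne0$ or $\beta_->0$. Let $U$ be an open set meeting $J_\omega$, with $\overline U\cap\Sigma_\omega=\emptyset$ if $q>1$. Then
\[
\lim_{r\to0}\frac{\log\Theta_\omega(q,U,r)}{\log(1/r)}=T(q).
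\]
Moreover, $\dim_HK_\omega(\alpha)=\inf_{q\in\R}\{q\alpha+T(q)\}$ for all $\alpha\in(0,\infty)$ with $h/\alpha\in I$.
\end{thm}

\begin{rem}
The restrictions in these statements cannot be dropped, even for one map. For $z^2-2$ we have $p(t)=(1-t)\log2$, while the points $\pm2$ have exponent $\log4$ and local dimension $1/2$. So a finite exceptional set is needed; compare \cite{MS,GPRR}. For a single map, $\delta$ is the hyperbolic dimension \cite{Pr}. Avila and Lyubich \cite{AL} found quadratic Julia sets of positive area with $\delta<2$. For these, $\dim_HJ>\delta$, the formula of Theorem \ref{thm Lq} fails at $q=0$, and $\dim_HL(0)>\delta$ by \cite{LPS}.
\end{rem}

When $\Omega$ is a point, $p(t)$ is for $t\ge0$ the tree pressure of \cite{Pr,PRS}, and the formula for $\dim_HL_\omega(\beta)$ is that of \cite{GPR,GPRR}. The proofs there use periodic points, Katok's horseshoes and conformal measures. Ours uses none of these. For random rational maps, Bowen's formula and multifractal spectra were obtained under expansion hypotheses in \cite{Ru,MSU}. For non-hyperbolic random maps, see \cite{LZ} on the dimension of harmonic measure and \cite{UZ} on Bowen's formula in the exponential family. Theorem \ref{thm main} does not contain the result of \cite{Ar}, since our maps have bounded degree.

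As far as we know, the statements on local dimensions are new in this generality even for a single map. They were known for hyperbolic maps \cite{Lo} and were studied for parabolic maps in \cite{By}. Makarov and Smirnov \cite{MS} treated the range $t<0$ of the pressure and its relation to harmonic measure; see also \cite{BMS} for the integral means spectrum. Przytycki and Rivera-Letelier \cite[Appendix B]{PR} studied the spectrum for maps which are expanding away from critical points and have arbitrarily small nice couples. Our theorems also apply in the presence of Cremer points, rotation domains or infinite renormalization.

The proof has two main ingredients. The first is a random conformal iterated function system, with one disc of fixed radius in each fiber, which contains a definite proportion of all inverse branches. Every preimage of a typical point can be matched with a map of this system at a subexponential cost in the derivative. This gives Theorem \ref{thm pressure} and the lower bounds. The second concerns discs on which $\mu_\omega$ is doubling. The mass of such a disc selects an iterate which is equicontinuous on the disc and expands it to a definite size, whatever the critical orbits do. This gives the upper bounds.

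Several tools come from earlier work. The count of inverse branches goes back to \cite{Ly,FLM}, and the area estimate for their diameters is used in \cite{BD}. Lemma \ref{lem path} is a variant of Przytycki's chain lemma \cite[Lemma 3.1]{Pr}. Passing from trees of preimages to hyperbolic subsystems follows an idea of \cite{PRS}, and the restriction to $U$ is modeled on the hidden tree pressure of \cite{GPRR}. The construction in Proposition \ref{prop Moran} is of the type used in \cite{GR,GPR}. Rivera-Letelier \cite{Ri} related doubling and polynomial lower bounds for the measure of maximal entropy to non-uniform hyperbolicity. For one map, Proposition \ref{prop lower mass} corresponds to one direction of his characterization of the topological Collet--Eckmann condition.

\subsection{Plan of the paper}
Section \ref{sec maps} contains estimates on equilibrium measures and inverse branches which hold for every sequence in $\cK$. In Section \ref{sec IFS} we construct the iterated function system, prove Theorem \ref{thm pressure} and interpret the Legendre transform of $p$. Theorems \ref{thm main} and \ref{thm Lq} are proved in Section \ref{sec multifractal}.

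\section{Random rational maps}\label{sec maps}

\subsection{Preliminaries on equilibrium measures}\label{sec prelim}
The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on $\cK$ unless we say otherwise. For a disc $B=B(x,r)$ we write $sB:=B(x,sr)$. By compactness there are $D,M\ge2$ such that every $f\in\cK$ has degree at most $D$, and $x\mapsto|f'(x)|$ is bounded by $M$ and $M$-Lipschitz.

Fix $\omega$. For integers $a\le b$ we write
\[
f_a:=f_{\theta^a\omega},\quad f_{a,b}:=f^{b-a}_{\theta^a\omega},\quad D_{a,b}:=\deg f_{a,b}\ge2^{b-a},\quad \mu_a:=\mu_{\theta^a\omega},\quad J_a:=J_{\theta^a\omega}.
\]
Let $V_{a,b}$ be the set of critical values of $f_{a,b}$. For $a\le k\le b$ we have
\begin{equation}\label{eq CV}
V_{a,b}=V_{k,b}\cup f_{k,b}(V_{a,k}),\qquad \#V_{a,b}\le2D(b-a).
\end{equation}
An \emph{inverse branch} of $f_{a,b}$ on a domain $W$ is a holomorphic map $g:W\to\Sph$ with $f_{a,b}\circ g=\mathrm{id}$. It satisfies $|g'|\ge M^{-(b-a)}$. Distinct inverse branches on $W$ have disjoint images.

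We recall the construction of $\mu_a$, with $dd^c$ normalized by $dd^c\log|z|=\delta_0$ on $\mathbb C$. For $f\in\cK$ write $f^*\lambda/\deg f=\lambda+dd^cu_f$ with $\int u_f\,d\lambda=0$. The functions $u_f$ are bounded in $C^1$. Hence the series
\[
G_a:=\sum_{k\ge a}D_{a,k}^{-1}\,u_{f_k}\circ f_{a,k}
\]
converges uniformly. Choose $\kappa\in(0,1)$ with $M^\kappa<2$. Then the functions $G_a$ are uniformly bounded and uniformly $\kappa$-H\"older. The limit defining $\mu_a$ exists, depends continuously on the sequence $(f_k)_{k\ge a}$, and satisfies
\begin{equation}\label{eq pullback}
\mu_a=\lambda+dd^cG_a,\qquad D_{a,b}\,\mu_a=f_{a,b}^*\mu_b=f_{a,b}^*\lambda+dd^c(G_b\circ f_{a,b}).
\end{equation}
Here $(f^*\nu)(A)$ is the $\nu$-integral of the number of preimages in $A$. Since $G_b$ is bounded, $\mu_b$ has no atoms. Thus, for Borel sets $A$,
\begin{equation}\label{eq Jacobian}
\mu_b(f_{a,b}(A))\le D_{a,b}\,\mu_a(A),\quad\text{with equality if $f_{a,b}$ is injective on $A$.}
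\end{equation}
For a disc $B$ of radius at most $1$, a \emph{cut-off function} for $B$ is a smooth function $\xi$ with $1_B\le\xi\le1_{\frac32B}$ such that $dd^c\xi$ has total variation at most an absolute constant. Such functions exist by scaling.

\begin{lemma}\label{lem mass}
There is $C_1$ such that the following hold for all $a\le b$ and all discs $B$ of radius $r\le1$.
\begin{itemize}
\item[(1)] If $s:=\diam f_{a,b}(\frac32B)\le1$, then $D_{a,b}\,\mu_a(B)\le C_1s^\kappa$. In particular, $\mu_a(B)\le Cr^\kappa$.
\item[(2)] If $D_{a,b}\,\mu_a(2B)\le1/2$, then $|f_{a,b}'|\le C_1/r$ on $\frac74B$.
\item[(3)] The support of $\mu_a$ is $J_a$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $y$ be the image of the center of $B$. On $B(y,2)$ we have $\mu_b=dd^cv$, where $v$ is $G_b$ plus a smooth local potential of $\lambda$. So $v$ is uniformly $\kappa$-H\"older, and we may assume $v(y)=0$. For a cut-off function $\xi$ for $B$,
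\[
D_{a,b}\,\mu_a(B)\le\int\xi\,dd^c(v\circ f_{a,b})=\int (v\circ f_{a,b})\,dd^c\xi\le C_1s^\kappa .
\]
The second assertion follows by taking $a=b$.

(2) By \eqref{eq Jacobian}, the map $f_{a,b}|_{2B}$ omits a set of $\mu_b$-measure at least $1/2$. By (1), this set contains three points at mutual distance at least $c$. By Montel's theorem, the meromorphic functions on the unit disc which omit such a triple form a normal family. Their spherical derivatives are therefore locally uniformly bounded, and we rescale.

(3) If $\mu_a(2B)=0$, then $\{f_{a,b}\}_b$ is normal on $B$ by (2). If this family is equicontinuous at $x$, then (1) applies to a small disc $B$ about $x$ for all $b$, and so $\mu_a(B)=0$.
\end{proof}

\subsection{Inverse branches}
We first record a spherical form of Koebe's theorem. We write $\|g'\|_B:=\sup_B|g'|$.

\begin{lemma}\label{lem Koebe}
There is $K_0\ge1$ with the following property. Let $B=B(y,r)$ with $r\le1$. Let $g$ be univalent on $2B$, and assume that some $f_{a,b}$ with $a<b$ is injective on $g(2B)$. Then $|g'|\ge\|g'\|_B/K_0$ on $B$, and
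\[
B(g(y),r\|g'\|_B/K_0)\subset g(B)\subset B(g(y),r\|g'\|_B),\qquad (r\|g'\|_B)^2\le C\lambda(g(B)).
\]
In particular, $\|g'\|_B\le C/r$.
\end{lemma}

\begin{proof}
By \eqref{eq Jacobian} we have $\mu_a(g(2B))\le1/2$. Hence $g$ omits two points at distance at least $c$. After composing with a M\"obius map of bounded distortion, we may assume that these are $0$ and $\infty$. Let $\zeta$ be a stereographic coordinate centered at $y$. By Koebe's theorems for zero-free univalent functions, both $|dg/d\zeta|$ and $|g|$ vary by a bounded factor on $B$. So does the spherical derivative. The other assertions follow by integration.
\end{proof}

\begin{lemma}\label{lem count}
Let $W$ be a simply connected domain disjoint from $V_{b-\ell,b}$. For every $a<b$, the map $f_{a,b}$ has at least $(1-4D2^{-\ell})D_{a,b}$ inverse branches on $W$.
\end{lemma}

\begin{proof}
Let $N_a$ be their number. For $a\ge b-\ell$ we have $N_a=D_{a,b}$. The images of the branches are disjoint and simply connected, and at most $2D$ of them contain a critical value of $f_{a-1}$. Thus $N_{a-1}\ge(N_a-2D)\deg f_{a-1}$, that is,
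\[
N_{a-1}/D_{a-1,b}\ge N_a/D_{a,b}-2D/D_{a,b}.
\]
Now sum over $a\le b-\ell$.
\end{proof}

The next lemma steers inverse branches into a prescribed disc. It matters that the error is only logarithmic in $r$.

\begin{lemma}\label{lem landing}
Let $a<b$ and let $B$ be a disc of radius at most $1$. Let $\gamma$ be univalent on $2B$, and assume that $\gamma(B)$ contains a disc of radius $r\le1$. Let $N$ be the number of inverse branches $\eta$ of $f_{a,b}$ on $\gamma(2B)$. For every disc $U$ of radius $s\le1$, at least
\[
D_{a,b}\,\mu_a(\tfrac14U)-(D_{a,b}-N)-C\big(\log(1/r)+s^{-2}\big)
\]
of these branches satisfy $\eta(\gamma(B))\subset U$.
\end{lemma}

\begin{proof}
Let $\nu$ be the normalized area on a disc of radius $r$ in $\gamma(B)$. Its logarithmic potential $v$ is continuous and satisfies $\nu=\lambda+dd^cv$ and $|v|\le C+\log(1/r)$. By \eqref{eq pullback},
\[
f_{a,b}^*\nu-D_{a,b}\,\mu_a=dd^c\big((v-G_b)\circ f_{a,b}\big).
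\]
Testing against a cut-off function for $\frac14U$ gives
\[
(f_{a,b}^*\nu)(\tfrac12U)\ge D_{a,b}\,\mu_a(\tfrac14U)-C(1+\log(1/r)).
\]
A point of $\gamma(B)$ has at most $D_{a,b}-N$ preimages which do not come from the branches $\eta$. Hence the left-hand side is at most $D_{a,b}-N$ plus the number of $\eta$ for which $\eta(\gamma(B))$ meets $\frac12U$. Finally, the sets $\eta(\gamma(B))$ are disjoint. By Lemma \ref{lem Koebe} applied to $\eta\circ\gamma$, at most $Cs^{-2}$ of them have diameter at least $s/2$.
\end{proof}

\begin{lemma}\label{lem path}
Let $n\ge1$, and let $y$ and $y'$ be at distance at least $e^{-n^{1/4}}$ from $V_{0,n}$. There is a bijection $x\mapsto x'$ from $f_{0,n}^{-1}(y)$ to $f_{0,n}^{-1}(y')$ such that
\[
\big|\log|f_{0,n}'(x)|-\log|f_{0,n}'(x')|\big|\le Cn^{3/4},\qquad \dist(x,x')\le \frac{e^{Cn^{3/4}}}{|f_{0,n}'(x)|}.
\]
\end{lemma}

\begin{proof}
Put $\varrho(w):=\dist(w,V_{0,n})$. By \eqref{eq CV}, the set $\{\varrho<u\}\cap B(y,s)$ has area at most $C\min\{s^2,nu^2\}$. Hence $\int_{B(y,s)}\varrho^{-1}d\lambda\le Cs\sqrt n$. Let $[y,z]$ be the shortest geodesic from $y$ to $z$. In polar coordinates about $y$ we obtain
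\[
\int\Big(\int_{[y,z]}\frac{|dw|}{\varrho(w)}\Big)d\lambda(z)\le C\int\frac{d\lambda(w)}{\varrho(w)\dist(w,y)}\le Cn^{3/4}.
\]
Indeed, the disc $B(y,\frac12e^{-n^{1/4}})$ contributes at most $C$, and its complement is covered by $O(n^{1/4})$ dyadic annuli, each contributing at most $C\sqrt n$. The same holds for $y'$. So for some $z$ the path $[y,z]\cup[z,y']$ has length at most $2\pi$, and the integral of $1/\varrho$ along it is at most $Cn^{3/4}$.

An arc from $w$ to $\partial B(w,\varrho(w)/4)$ inside this disc contributes at least $1/5$ to the integral. Therefore the path splits into $O(n^{3/4})$ arcs, each contained in such a closed disc. All inverse branches of $f_{0,n}$ exist on the doubles of these discs. Lifting the path gives the bijection. By Lemma \ref{lem Koebe}, $|f_{0,n}'|$ varies by a factor at most $e^{Cn^{3/4}}$ along each lift, which gives both estimates.
\end{proof}

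\section{A random conformal iterated function system and its pressure}\label{sec IFS}

\subsection{Construction of the system}
For small $\rho>0$, choose a finite set $\mathcal Z$ with $\#\mathcal Z\le C\rho^{-2}$ such that the discs $B(z,\rho/4)$, $z\in\mathcal Z$, cover $\Sph$. Put $c_0:=1/(2\#\mathcal Z)$, let $\ell$ be the least integer with $4D2^{-\ell}\le c_0/2$, and define
\[
\Sigma_b:=V_{b-\ell,b},\qquad \Sigma_\omega:=\Sigma_0 .
\]
By \eqref{eq CV} and Lemma \ref{lem mass}(1), the $5\rho$-neighborhood of $\Sigma_b$ has $\mu_b$-measure at most $C\rho^\kappa\log(1/\rho)$. We fix $\rho\le1/2$, depending only on $\cK$, so small that this is at most $1/2$. Then there is $z_b\in\mathcal Z$ such that the disc $B_b:=B(z_b,\rho)$ satisfies
\begin{equation}\label{eq marked}
4B_b\cap\Sigma_b=\emptyset,\qquad \mu_b(\tfrac14B_b)\ge c_0 .
\end{equation}
We take the first such point in a fixed ordering of $\mathcal Z$. Then $z_b$ is a measurable function of $\theta^b\omega$.

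For $a<b$, let $\Phi_{a,b}$ be the set of inverse branches $g$ of $f_{a,b}$ on $2B_b$ such that $g(2B_b)\subset B_a$. For any inverse branch on $2B_b$ we write $\|g'\|:=\|g'\|_{B_b}$. Composition is an injection $\Phi_{a,k}\times\Phi_{k,b}\to\Phi_{a,b}$. By Lemma \ref{lem Koebe},
\begin{equation}\label{eq chain}
K_0^{-1}\|g_1'\|\|g_2'\|\le\|(g_1\circ g_2)'\|\le\|g_1'\|\|g_2'\|\qquad(g_1\in\Phi_{a,k},\ g_2\in\Phi_{k,b}),
\end{equation}
\begin{equation}\label{eq sizes}
M^{-(b-a)}\le\|g'\|\le C\quad(g\in\Phi_{a,b}),\qquad \sum_{g\in\Phi_{a,b}}\|g'\|^2\le C .
\end{equation}
Let $\phi$ be an inverse branch of $f_{0,n}$ on $2B_n$, and let $x=\phi(w)$ with $w\in B_n$. Lemma \ref{lem Koebe}, applied to $B_n$ and to $B(w,\rho/2)$, together with \eqref{eq Jacobian} and \eqref{eq marked} gives
\begin{equation}\label{eq cylinder}
\begin{gathered}
B(x,c\|\phi'\|)\subset\phi(2B_n),\qquad \phi(B_n)\subset B(x,C\|\phi'\|),\\
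c_0/D_{0,n}\le\mu_0(\phi(B_n))\le\mu_0(\phi(2B_n))\le1/D_{0,n}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem system}
There is $N_0$, depending only on $\cK$, such that the following hold.
\begin{itemize}
\item[(1)] Let $a<b$, and let $B$ be a disc of radius $s\le1$ with $2B\cap\Sigma_b=\emptyset$. At least $c_0D_{a,b}/2-C(1+\log(1/s))$ inverse branches of $f_{a,b}$ on $2B$ map $B$ into $B_a$.
\item[(2)] If $b-a\ge N_0$, then $\#\Phi_{a,b}\ge c_0D_{a,b}/4$, and $\|g'\|\le C2^{-(b-a)/2}$ for some $g\in\Phi_{a,b}$.
\item[(3)] If $b-a\ge N_0$ and $W$ is a set with $\#W<c_02^{b-a}/4$, then $g(2B_b)\cap W=\emptyset$ for some $g\in\Phi_{a,b}$.
\item[(4)] If an open set $U$ meets $J_0$, then there are $a>0$ and an inverse branch $\psi$ of $f_{0,a}$ on $2B_a$ such that $\overline{\psi(B_a)}\subset U$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (1) follows from Lemma \ref{lem count} and from Lemma \ref{lem landing} with $\gamma=\mathrm{id}$ and $U=B_a$. Taking $B=2B_b$ gives the first part of (2), and the second part then follows from \eqref{eq sizes}. Assertion (3) holds because the sets $g(2B_b)$ are disjoint.

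For (4), take a disc $U'$ of radius $s\le1$, centered in $J_0$, whose closure lies in $U$. For large $k$, (3) provides $g\in\Phi_{k,2k}$ whose image avoids $V_{0,k}$. All inverse branches of $f_{0,k}$ exist on this image, and $g(B_{2k})$ contains a disc of radius $cM^{-k}$. By Lemma \ref{lem landing}, at least $2^k\mu_0(\frac14U')-C(k+s^{-2})$ of these branches $\eta$ map $g(B_{2k})$ into $U'$. This number is positive for large $k$. Put $a=2k$ and $\psi=\eta\circ g$.
\end{proof}

\subsection{The pressure of the system}
For $b-a\ge N_0$ define
\[
X_{a,b}(t):=\log\sum_{g\in\Phi_{a,b}}\|g'\|^t .
\]
This is a measurable function of $\omega$. To see this, fix $B_a$ and $B_b$. The branches take values in $B_a$, so they form a normal family, and by Hurwitz's theorem distinct branches have distinct limits. Hence the sum is an upper semicontinuous function of the rational map $f_{a,b}$.

\begin{prop}\label{prop ergodic}
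There are a convex non-increasing Lipschitz function $p$, with $p(0)=h$ and $p(2)\le0$, and a set $\Omega_0$ of full measure such that the following holds. For all $\omega\in\Omega_0$ and $t\in\R$ we have $\log D_{0,n}=nh+o(n)$ and
\[
X_{a,b}(t)=(b-a)p(t)+o(|a|+|b|)\qquad\text{as }|a|+|b|\to\infty,\ b-a\ge N_0 .
\]
\end{prop}

\begin{proof}
Fix a rational $t$ and omit it from the notation. By \eqref{eq chain}, \eqref{eq sizes} and Lemma \ref{lem system}(2), there is $C$ depending on $t$ such that
\begin{equation}\label{eq super}
|X_{a,b}|\le C(b-a),\qquad X_{a,b}\ge X_{a,k}+X_{k,b}-C
\end{equation}
whenever all the intervals have length at least $N_0$. Kingman's theorem for $\theta^{N_0}$ shows that $X_{0,n}/n$ converges almost surely along the multiples of $N_0$. Comparing with multiples of $N_0$ at distance between $N_0$ and $2N_0$ from $n$, on either side, we see from \eqref{eq super} that the whole sequence converges. Its limit $\varphi$ is bounded and satisfies $\varphi\ge\varphi\circ\theta^k$ for all $k\ge N_0$. Since $\theta$ preserves $\PP$, equality holds almost surely. So $\varphi$ is invariant, and it equals a constant $p=p(t)$.

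Given $\eps>0$, choose $A$ such that the set
\[
\Gamma:=\{\omega:|X_{0,n}-np|\le\eps n+A\text{ for all }n\ge N_0\}
\]
has positive measure. Apply Birkhoff's theorem to $\theta$ and $\theta^{-1}$. For almost every $\omega$ and every integer $a$ we find $a_-\le a-N_0$ and $a_+\ge a+N_0$ such that $\theta^{a_\pm}\omega\in\Gamma$ and $a_+-a_-\le\eps|a|+A'(\omega)$. If $b-a_+\ge N_0$, then \eqref{eq super} gives
\[
X_{a_+,b}-C(a_+-a_-)\le X_{a,b}\le X_{a_-,b}+C(a_+-a_-).
\]
Thus $|X_{a,b}-(b-a)p|\le C\eps(|a|+|b|)+A''(\omega)$. If $b-a_+<N_0$, the same bound follows from the first inequality in \eqref{eq super}. Intersecting countably many sets of full measure proves the assertion for rational $t$.

The functions $X_{a,b}(t)/(b-a)$ are convex and uniformly Lipschitz in $t$, so the assertion extends to all $t$. The other properties follow from \eqref{eq sizes}, Lemma \ref{lem system}(2) and Birkhoff's theorem for $\log\deg f_\omega$.
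\end{proof}

From now on we fix $\omega\in\Omega_0$, and we often omit it from the notation.

\subsection{The tree pressure}
Let $Y_\omega$ consist of $\bigcup_{n\ge1}V_{0,n}$ and of all points which lie within $e^{-n^{1/4}}$ of $V_{0,n}$ for infinitely many $n$. Since $\sum_nne^{-sn^{1/4}}<\infty$ for all $s>0$, this set has Hausdorff dimension zero.

\begin{proof}[Proof of Theorem \ref{thm pressure}]
Fix $y\notin Y_\omega$, $t$ and $U$. In this proof constants may depend on $U$. Let $n$ be large and let $m:=\lfloor n^{1/5}\rfloor$. By Lemma \ref{lem system}(3) there is $g\in\Phi_{n,n+m}$ with
\[
g(2B_{n+m})\cap V_{-m,n}=\emptyset .
\]
The point $y':=g(z_{n+m})\in B_n$ is at distance at least $cM^{-m}\ge e^{-n^{1/4}}$ from $V_{0,n}$. Let $x\mapsto x'$ be the bijection of Lemma \ref{lem path}.

\emph{Upper bound.} For $x\in f_{0,n}^{-1}(y)$, let $\gamma_x$ be the inverse branch of $f_{0,n+m}$ on $2B_{n+m}$ with $f_{0,n}\circ\gamma_x=g$ and $\gamma_x(z_{n+m})=x'$. Then
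\begin{equation}\label{eq gamma}
\log\|\gamma_x'\|=-\log|f_{0,n}'(x)|+O(n^{3/4}).
\end{equation}
By \eqref{eq CV}, the image of $\gamma_x$ avoids $V_{-m,0}$, so all inverse branches of $f_{-m,0}$ exist on it. Also, $\gamma_x(B_{n+m})$ contains a disc of radius $cM^{-n-m}$. Since $c_02^m-Cn>0$, Lemma \ref{lem landing} gives an inverse branch $\eta_x$ of $f_{-m,0}$ with
\begin{equation}\label{eq eta}
\eta_x(\gamma_x(B_{n+m}))\subset B_{-m}.
\end{equation}
Fix $g_0\in\Phi_{n+m,n+m+N_0}$ and put
\[
\phi_x:=\eta_x\circ\gamma_x\circ g_0\in\Phi_{-m,n+m+N_0}.
\]
The map $x\mapsto\phi_x$ is injective, because $f_{-m,0}\circ\phi_x=\gamma_x\circ g_0$. From \eqref{eq gamma} and $|\eta_x'|\ge M^{-m}$ we get
\begin{equation}\label{eq match one}
\log\|\phi_x'\|\ge-\log|f_{0,n}'(x)|-Cn^{3/4}.
\end{equation}

Now suppose that $\dist(U,\Sigma_0)\ge2s$ for some $s\in(0,1]$, and let $x\in U$. We claim that $\eta_x$ can be chosen so that
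\begin{equation}\label{eq match two}
\log\|\phi_x'\|\le-\log|f_{0,n}'(x)|+Cn^{4/5}.
\end{equation}
If $|f_{0,n}'(x)|\le e^{n^{4/5}}$, this follows from $\|\phi_x'\|\le C$. Otherwise, \eqref{eq gamma} and Lemma \ref{lem path} show that $\gamma_x(B_{n+m})\subset B(x,s)$ for large $n$. In this case we take for $\eta_x$ a branch given by Lemma \ref{lem system}(1) for the disc $B(x,s)$. It satisfies \eqref{eq eta}, and $|\eta_x'|\le C/s$ on $B(x,s)$ by Lemma \ref{lem Koebe}. This proves the claim.

Using \eqref{eq match one} if $t\ge0$ and \eqref{eq match two} if $t<0$, we obtain
\[
\log Z_n(t,U,y)\le X_{-m,n+m+N_0}(t)+C|t|n^{4/5}=np(t)+o(n).
\]

\emph{Lower bound.} Take $a$ and $\psi$ from Lemma \ref{lem system}(4), and let $k:=\lfloor n^{5/6}\rfloor$. Choose $g_1\in\Phi_{a,a+k}$ with $\|g_1'\|\le C2^{-k/2}$. For $\phi\in\Phi_{a+k,n}$, the points $x_\phi':=\psi(g_1(\phi(y')))$ are distinct preimages of $y'$ lying in $\psi(B_a)$, and
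\[
cM^{-k}\|\phi'\|\le|f_{0,n}'(x_\phi')|^{-1}\le C2^{-k/2}\|\phi'\|\le C2^{-k/2}.
\]
By Lemma \ref{lem path}, the corresponding preimage $x_\phi$ of $y$ is within $e^{Cn^{3/4}}2^{-k/2}$ of $x_\phi'$. So it lies in $U$ for large $n$. Therefore
\[
\log Z_n(t,U,y)\ge X_{a+k,n}(t)-C|t|n^{5/6}=np(t)+o(n).\qedhere
\]
\end{proof}

\subsection{The Legendre transform of the pressure}
Put $S(\beta):=\inf_t\{p(t)+t\beta\}$, so that $F(\beta)=S(\beta)/\beta$. We do not know that $p$ is differentiable, so we use composition of branches to reach every $\beta\in I$.

\begin{prop}\label{prop Legendre}
The function $S$ is continuous, concave and non-negative on $I\subset[0,\infty)$, and equals $-\infty$ outside $I$. We have $p(t)=\max_{\beta\in I}\{S(\beta)-t\beta\}$. Moreover, for every $\eps\in(0,1)$ there is $N(\eps)$ such that the following holds for $b\ge N(\eps)$, $0\le a\le(1-\eps)b$ and $\beta\in I$. At least $e^{(S(\beta)-\eps)(b-a)}$ maps $g\in\Phi_{a,b}$ satisfy
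\begin{equation}\label{eq slope}
\big|\log\|g'\|+\beta(b-a)\big|\le\eps(b-a).
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal A$ be the set of $(\beta,s)\in\R^2$ with the following property: for every $\eps\in(0,1)$, all large $b$ and all $0\le a\le(1-\eps)b$, at least $e^{(s-\eps)(b-a)}$ maps $g\in\Phi_{a,b}$ satisfy \eqref{eq slope}. This set is closed and lies in $[0,\log M]\times(-\infty,\log D]$. It is convex: divide $[a,b]$ in the required proportion, compose the maps belonging to the two parts, and use \eqref{eq chain}. If $(\beta,s)\in\mathcal A$, then $(\beta,s')\in\mathcal A$ for all $s'\le\max\{s,0\}$, because a positive integer is at least $1$.

Suppose that $p$ is differentiable at $t$, and put $\beta=-p'(t)$ and $n=b-a$. Given $\eps'>0$, choose $u>0$ with $p(t\pm u)\pm u\beta-u\eps'<p(t)$. The maps with $\log\|g'\|>-(\beta-\eps')n$ contribute at most $\exp(X_{a,b}(t+u)+u(\beta-\eps')n)$ to $\sum_g\|g'\|^t$. Those with $\log\|g'\|<-(\beta+\eps')n$ contribute at most $\exp(X_{a,b}(t-u)-u(\beta+\eps')n)$. In the range $n\ge\eps b$, both quantities are exponentially smaller than the whole sum, by Proposition \ref{prop ergodic}. So the remaining maps number at least $\exp(n(p(t)+t\beta-|t|\eps')+o(n))$. Hence $(\beta,p(t)+t\beta)\in\mathcal A$.

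It follows that $\mathcal A$ is the region under the graph of a non-negative, concave, upper semicontinuous function $\sigma$ on a non-empty compact interval $I'$. Such a function is continuous. The definition of $\mathcal A$ gives $p(t)\ge\max_{I'}\{\sigma(\beta)-t\beta\}$. We have just shown that equality holds for a dense set of $t$, so it holds for all $t$. Letting $t\to\pm\infty$ gives $I'=I$. By Legendre duality, $S=\sigma$ on $I$ and $S=-\infty$ elsewhere. Finally, $N(\eps)$ can be chosen independently of $\beta$ because $S$ is uniformly continuous on $I$.
\end{proof}

Since $p(0)>0\ge p(2)$, we have $\beta_+>0$. The inequality $p(t)\le qh$ holds if and only if $S(\beta)-t\beta\le qh$ for all $\beta\in I\setminus\{0\}$. Hence
\begin{equation}\label{eq T}
T(q)=\sup_{\beta\in I\setminus\{0\}}\frac{S(\beta)-qh}{\beta},\qquad \delta=T(0)=\sup_{\beta\in I\setminus\{0\}}F(\beta).
\end{equation}
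If $\beta_-=0$, then $0\le S(0)\le p(2)\le0$. By concavity, in this case
\begin{equation}\label{eq zero}
p\ge0\qquad\text{and}\qquad\lim_{\beta\downarrow0}F(\beta)=\delta .
\end{equation}

\section{Multifractal analysis of Lyapunov exponents and local dimensions}\label{sec multifractal}

\subsection{Comparison of the two exponents}

\begin{lemma}\label{lem inclusion}
If $\overline\chi(x)>0$, then $\ld(x)\le h/\overline\chi(x)$. For all $\beta>0$ we have $L_\omega(\beta)\subset K_\omega(h/\beta)$.
\end{lemma}

\begin{proof}
Put $a_n:=|f_{0,n}'(x)|$. If $a_n\ge2C_1$, then Lemma \ref{lem mass}(2) with $r=2C_1/a_n$ gives
\[
\mu_0(B(x,4C_1/a_n))>1/(2D_{0,n}).
\]
This proves the first assertion. It also shows that $\ud(x)\le h/\beta$ for $x\in L_\omega(\beta)$.

Let $x\in L_\omega(\beta)$ and $\eps>0$. For large $n$ and all $0\le k\le n$ we have $a_k\le e^{n(\beta+\eps)}$ and $a_{k+1}/a_k\ge e^{-\eps n}$. Put $r:=e^{-n(\beta+3\eps)}$. Let $r_k$ be the radius of the smallest closed disc about $f_{0,k}(x)$ containing $f_{0,k}(B(x,r))$. Then $r_{k+1}\le r_k(a_{k+1}/a_k+Mr_k)$. By induction on $k\le n$,
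\[
r_k\le(1+2Me^{-\eps n})^ka_kr\le2a_kr\le2e^{-2\eps n}.
\]
Lemma \ref{lem mass}(1) now gives $\mu_0(B(x,2r/3))\le C_1/D_{0,n}$. Hence $\ld(x)\ge h/(\beta+3\eps)$.
\end{proof}

\subsection{Lower bounds}
Choose numbers $\eps_j\to0$ in $(0,1)$ and integers $0=n_0<n_1<\cdots$ as follows. Take $n_1\ge N(\eps_1)$ and $n_j:=\lceil n_{j-1}/(1-\eps_j)\rceil$ for $j\ge2$. Let $\eps_j$ tend to zero so slowly that $n_{j-1}\ge N(\eps_j)$ for $j\ge2$ and $\eps_jn_{j-1}\to\infty$. Then $\Delta_j:=n_j-n_{j-1}\to\infty$ and
\[
E_j:=\Delta_{j+1}+\sum_{k\le j}(1+\eps_k\Delta_k)=o(n_j).
\]

\begin{prop}\label{prop Moran}
Let $(\tau_j)$ be a sequence in $I\setminus\{0\}$, put $s_j:=\sum_{k\le j}\tau_k\Delta_k$, and assume that $E_j=o(s_j)$. There is a non-empty set $\Lambda\subset J_0$ with $\dim_H\Lambda\ge\liminf_jF(\tau_j)$ such that, for all $x\in\Lambda$ and $j\ge1$,
\begin{gather}
\log|f_{0,n}'(x)|=s_j+O(E_j)\qquad(n_j\le n\le n_{j+1}),\label{eq Moran der}\\
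\mu_0(B(x,e^{-s_j-CE_j}))\le1/D_{0,n_j}\le c_0^{-1}\mu_0(B(x,e^{-s_j+CE_j})).\label{eq Moran mass}
\end{gather}
\end{prop}

\begin{proof}
Let $\mathcal G_j\subset\Phi_{n_{j-1},n_j}$ be the family given by Proposition \ref{prop Legendre} for $\beta=\tau_j$ and $\eps=\eps_j$. For $\phi=g_1\circ\dots\circ g_j$ with $g_k\in\mathcal G_k$, we have by \eqref{eq chain}
\begin{equation}\label{eq Moran size}
\log\|\phi'\|=-s_j+O(E_j-\Delta_{j+1}).
\end{equation}
For fixed $j$ the sets $\phi(2B_{n_j})$ are disjoint. For each sequence $(g_k)\in\prod_k\mathcal G_k$, the compact sets $g_1\circ\dots\circ g_j(\overline{B_{n_j}})$ decrease to one point $x$. This point lies in $g_1\circ\dots\circ g_j(B_{n_j})$ for every $j$. Let $\Lambda$ be the set of these points.

By \eqref{eq Moran size} and Lemma \ref{lem Koebe}, $\log|f_{0,n}'(x)|=s_j+O(E_j)$ for $n=n_j$ and for $n=n_{j+1}$. The intermediate values of $n$ follow from $|f_k'|\le M$. This proves \eqref{eq Moran der}. The derivatives at $x$ are unbounded, so $\Lambda\subset J_0$. The inequalities \eqref{eq Moran mass} follow from \eqref{eq cylinder}.

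Let $\nu$ be the image on $\Lambda$ of the product of the uniform measures on the sets $\mathcal G_k$. By \eqref{eq cylinder}, the disc $B(x,e^{-s_j-CE_j})$ meets only one of the sets $\phi(2B_{n_j})$. Hence
\[
\log\nu(B(x,e^{-s_j-CE_j}))\le-\sum_{k\le j}F(\tau_k)\tau_k\Delta_k+E_j .
\]
We have $s_j\to\infty$, $E_j=o(s_j)$ and $s_{j+1}/s_j\to1$. So the lower local dimension of $\nu$ is at least $\liminf_jF(\tau_j)$ at every point of $\Lambda$. The mass distribution principle completes the proof.
\end{proof}

\subsection{Doubling discs and upper bounds}
A disc $B$ is \emph{$Q$-doubling} if $0<\mu_0(2B)\le Q\mu_0(B)$. The following proposition turns a geometric property of $\mu_0$ into a term of the partition function.

\begin{prop}\label{prop doubling}
For every $Q\ge1$ there are a constant $C_Q$ and a finite set $\mathcal Y_Q\subset\Sph\setminus Y_\omega$ with the following property. For every $Q$-doubling disc $B$ of sufficiently small radius $r$, there are $n\ge1$ and $w\in2B$ such that $f_{0,n}(w)\in\mathcal Y_Q$ and
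\[
\frac1{2DQ}\le D_{0,n}\,\mu_0(B)\le\frac12,\qquad C_Q^{-1}\le r|f_{0,n}'(w)|\le C_Q .
\]
Moreover, $n\to\infty$ as $r\to0$, uniformly in $B$.
\end{prop}

\begin{proof}
Let $n$ be the largest integer with $D_{0,n}\,\mu_0(2B)\le1/2$. Then $D_{0,n}\,\mu_0(2B)>1/(2D)$. This gives the first pair of inequalities. Since $\mu_0(2B)\le Cr^\kappa$, it also gives the last assertion.

Put $R:=f_{0,n}$. By Lemma \ref{lem mass}(2), $|R'|\le C_1/r$ on $\frac74B$. By Lemma \ref{lem mass}(1), the diameter of $R(\frac32B)$ is bounded below in terms of $Q$. So there is $w_0\in\frac32B$ with $|R'(w_0)|\ge c_Q/r$, where $c_Q>0$ depends only on $Q$ and $\cK$. The upper bound on $|R'|$ shows that $R$ maps $B(w_0,cr)$ into $B(R(w_0),1)$. By Cauchy's estimates in stereographic coordinates, there is $\eps_Q\in(0,1/4)$ such that $|R'|\ge c_Q/(2r)$ on the closure of $B(w_0,\eps_Qr)$. Lifting geodesics issuing from $R(w_0)$, we see that
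\[
R(B(w_0,\eps_Qr))\supset B(R(w_0),c_Q\eps_Q/2).
\]
Since $\Sph\setminus Y_\omega$ is dense, it contains a finite set $\mathcal Y_Q$ which meets every disc of radius $c_Q\eps_Q/2$. This gives $w$.
\end{proof}

We write $Z_n(t,U,\mathcal Y_Q):=\sum_{y\in\mathcal Y_Q}Z_n(t,U,y)$. This quantity is finite for every $n$, and Theorem \ref{thm pressure} gives its growth rate. We also put
\[
u_k(x):=-\log_2\mu_0(B(x,2^{-k})).
\]
The sequence $u_k(x)$ is non-decreasing, and the lower and upper limits of $u_k(x)/k$ are $\ld(x)$ and $\ud(x)$. Suppose that $u_{k-1}(x)\ge\alpha(k-1)$ and $u_k(x)<\alpha k$. We call this a \emph{downcrossing of $\alpha$ at $k$}. In that case
\begin{equation}\label{eq crossing}
B(x,2^{-k})\text{ is $2^\alpha$-doubling}\qquad\text{and}\qquad\alpha(k-1)\le u_k(x)<\alpha k .
\end{equation}

\begin{lemma}\label{lem scales}
Let $0<\alpha<\infty$ and $\ld(x)\le\alpha\le\ud(x)$. Let $Q\ge2^{\alpha+1}$ and $\eps>0$. For infinitely many $n$ there is $w\in f_{0,n}^{-1}(\mathcal Y_Q)$ such that
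\[
\big|\log|f_{0,n}'(w)|-nh/\alpha\big|\le\eps n,\qquad\dist(x,w)\le2C_Q/|f_{0,n}'(w)| .
\]
\end{lemma}

\begin{proof}
Let $\eps'\in(0,1)$. We claim that for infinitely many $k$ the disc $B(x,2^{-k})$ is $Q$-doubling and $|u_k(x)/k-\alpha|\le\eps'$. If $u_k(x)/k\to\alpha$, this holds because $u_k(x)-u_{k-1}(x)\le\alpha+1$ infinitely often. Otherwise, choose $\alpha'$ strictly between $\ld(x)$ and $\ud(x)$ with $|\alpha'-\alpha|<\eps'/2$. There are infinitely many downcrossings of $\alpha'$, and \eqref{eq crossing} proves the claim.

Apply Proposition \ref{prop doubling} to these discs. It gives $\log_2D_{0,n}=u_k(x)+O(1)$ and $\log_2|f_{0,n}'(w)|=k+O(1)$. Since $\log D_{0,n}=nh+o(n)$, the lemma follows if $\eps'$ is small.
\end{proof}

\begin{prop}\label{prop upper}
Let $\beta>0$ and $H(\beta):=\{x:\ld(x)\le h/\beta\le\ud(x)\}$. If $\beta\in I$, then $\dim_HH(\beta)\le F(\beta)$. If $\beta\notin I$, then $H(\beta)\subset\Sigma_\omega$. Moreover, $\dim_H\{x:\ld(x)<\infty\}\le\delta$.
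\end{prop}

\begin{proof}
Let $Q:=2^{h/\beta+1}$, $0<\eps<\beta$ and $t\in\R$. Let $U$ be an open set meeting $J_0$ whose closure avoids $\Sigma_\omega$. Let $W_n$ be the set of $w\in U\cap f_{0,n}^{-1}(\mathcal Y_Q)$ with $|\log|f_{0,n}'(w)|-n\beta|\le\eps n$. By Theorem \ref{thm pressure},
\[
\#W_n\le e^{n(t\beta+|t|\eps)}Z_n(t,U,\mathcal Y_Q)=\exp\big(n(p(t)+t\beta+|t|\eps)+o(n)\big).
\]
By Lemma \ref{lem scales}, every point of $H(\beta)\cap U$ lies within $2C_Qe^{-n(\beta-\eps)}$ of $W_n$ for infinitely many $n$.

If $\beta\notin I$, choose $t$ and $\eps$ with $p(t)+t\beta+|t|\eps<0$. Then $W_n$ is empty for large $n$, and so $H(\beta)\cap U=\emptyset$. If $\beta\in I$, these covers give
\[
\dim_H(H(\beta)\cap U)\le\frac{p(t)+t\beta+|t|\eps}{\beta-\eps}.
\]
Let $\eps\to0$ and take the infimum over $t$. Countably many sets $U$ cover $J_0\setminus\Sigma_\omega$, and $H(\beta)\subset J_0$. This proves the first two assertions.

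For the last one, fix $A>0$ and let $Q:=2^{A+1}$. Note that $\ld\ge\kappa$ everywhere. Apply Lemma \ref{lem scales} with $\alpha=\ld(x)$. Every $x$ with $\ld(x)\le A$ then lies, for infinitely many $n$, within $2C_Q/|f_{0,n}'(w)|$ of a point $w\in f_{0,n}^{-1}(\mathcal Y_Q)$ with $|f_{0,n}'(w)|\ge e^{nh/(2A)}$. For $s>\delta$, the sum of $|f_{0,n}'(w)|^{-s}$ over all such pairs $(n,w)$ is at most
\[
\sum_ne^{-(s-\delta)nh/(2A)}Z_n(\delta,\Sph,\mathcal Y_Q).
\]
This series converges because $p(\delta)=0$. Hence $\dim_H\{\ld\le A\}\le\delta$ for every $A$.
\end{proof}

\begin{prop}\label{prop lower mass}
Suppose that $\beta_->0$, and let $\alpha>h/\beta_-$. There is $r_0>0$, depending on $\omega$ and $\alpha$, such that $\mu_0(B(x,r))\ge r^\alpha$ for all $x\in J_0$ and $r\le r_0$.
\end{prop}

\begin{proof}
Since $\alpha>h/\beta_-$ is arbitrary, it suffices to show that $u_{k-1}(x)<\alpha k$ for all $x\in J_0$ and all large $k$, uniformly in $x$. Suppose that $u_{k-1}(x)\ge\alpha k$.

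Like every finite measure on the sphere, $\mu_0$ has lower local dimension at most $2$ almost everywhere. It has no atoms, and it charges $B(x,2^{-k})$. So there is $\tilde x\in B(x,2^{-k})\setminus\Sigma_\omega$ with $\ld(\tilde x)\le2$. By Proposition \ref{prop upper} we have $h/\ld(\tilde x)\in I$, and thus $\ld(\tilde x)<\alpha$. On the other hand, $u_k(\tilde x)\ge u_{k-1}(x)\ge\alpha k$. Hence $\tilde x$ has a downcrossing of $\alpha$ at some $k'>k$.

Apply Proposition \ref{prop doubling} to $B(\tilde x,2^{-k'})$ with $Q=2^\alpha$. By \eqref{eq crossing}, we obtain $n$ and $w\in f_{0,n}^{-1}(\mathcal Y_Q)$ with $|f_{0,n}'(w)|\le CD_{0,n}^{1/\alpha}$, where $C$ depends on $\alpha$. Since $\beta_->h/\alpha$, there is $t>0$ with $p(t)<-th/\alpha$. The inequality
\[
Z_n(t,\Sph,\mathcal Y_Q)\ge C^{-t}D_{0,n}^{-t/\alpha}
\]
contradicts Theorem \ref{thm pressure} if $n$ is large, which is the case when $k$ is large.
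\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $0<\beta_1\le\beta_2$ be in $I$. Let $\tau_j$ take the values $\beta_1$ and $\beta_2$ alternately, on runs so long that
\[
\liminf_j s_j/n_j=\beta_1,\qquad\limsup_j s_j/n_j=\beta_2 .
\]
Since $s_j\ge\beta_1n_j$, Proposition \ref{prop Moran} applies. It gives a non-empty set $\Lambda$ with $\dim_H\Lambda\ge\min\{F(\beta_1),F(\beta_2)\}$. By \eqref{eq Moran der}, we have $\underline\chi=\beta_1$ and $\overline\chi=\beta_2$ on $\Lambda$.

For small $r$, define $j$ by $s_j\le\log(1/r)<s_{j+1}$. Recall that $E_j=o(n_j)$, that $n_{j+1}/n_j\to1$, and that $s_j-s_i\ge\beta_1(n_j-n_i)$ for $i\le j$. So there are indices $i\le j\le i'$, with $n_i/n_j\to1$ and $n_{i'}/n_j\to1$ as $r\to0$, such that
\[
e^{-s_{i'}+CE_{i'}}\le r\le e^{-s_i-CE_i}.
\]
By \eqref{eq Moran mass}, $\log\mu_0(B(x,r))/\log r=(1+o(1))hn_j/s_j$ for $x\in\Lambda$. Thus $\Lambda\subset K_\omega(h/\beta_2,h/\beta_1)$. The latter set lies in $H(\beta_1)\cap H(\beta_2)$, so Proposition \ref{prop upper} gives (2).

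For $\beta_1=\beta_2=\beta$ we have $\Lambda\subset L_\omega(\beta)$. For every $\beta>0$, Lemma \ref{lem inclusion} gives $L_\omega(\beta)\subset K_\omega(h/\beta)\subset H(\beta)$. Together with Proposition \ref{prop upper}, this proves (1).

By (1), \eqref{eq T}, Lemma \ref{lem inclusion} and Proposition \ref{prop upper},
\[
\delta\le\dim_H\{\overline\chi>0\}\le\dim_H\{\ld<\infty\}\le\delta .
\]
If $\beta_->0$, then $J_0=\{\ld<\infty\}$ by Proposition \ref{prop lower mass}. If $\beta_-=0$, let $\tau_j\in I\setminus\{0\}$ decrease to zero so slowly that $E_j=o(\tau_jn_j)$. Then $\tau_jn_j\le s_j=o(n_j)$. Proposition \ref{prop Moran} and \eqref{eq zero} give a subset of $L_\omega(0)$ of dimension at least $\delta$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Lq}]
Here constants may depend on all the fixed data, but not on $r$.

\emph{Lower bound.} Let $\beta\in I\setminus\{0\}$ and $0<\eps<\beta$, and take $a$ and $\psi$ from Lemma \ref{lem system}(4). By Proposition \ref{prop Legendre}, for large $n$ there are at least $e^{n(S(\beta)-\eps)}$ maps $\phi=\psi\circ g$ with $g\in\Phi_{a,n}$ and $|\log\|\phi'\|+n\beta|\le\eps n$. For each of them choose $x_\phi\in\phi(B_n)\cap J_0\subset U$. We use \eqref{eq cylinder}.

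If $q\le0$, take the largest $n$ with $r\le ce^{-n(\beta+\eps)}$. Then the discs $B(x_\phi,r)$ are disjoint and have mass at most $1/D_{0,n}$. If $q>0$, take the least $n$ with $r\ge Ce^{-n(\beta-\eps)}$. Then these discs have mass at least $c_0/D_{0,n}$. Their centers are $ce^{-n(\beta+\eps)}$-separated, so there is a disjoint subfamily of proportion at least $ce^{-4\eps n}$. In both cases, letting $\eps\to0$ gives
\[
\liminf_{r\to0}\frac{\log\Theta_\omega(q,U,r)}{\log(1/r)}\ge\frac{S(\beta)-qh}{\beta}.
\]
By \eqref{eq T}, the supremum of the right-hand side is $T(q)$.

\emph{Upper bound.} We may assume that $T(q)<\infty$. If $q\le0$, then $\beta_->0$, by hypothesis or by \eqref{eq zero}, and so $p$ is strictly decreasing. In all cases $p$ is strictly decreasing where it is positive. Hence $p(t)<qh$ for every $t>T(q)$. Fix such a $t$. If $q\le1$, then $t>0$, and we put $U':=\Sph$. Otherwise let $U'$ be a neighborhood of $\overline U$ whose closure avoids $\Sigma_\omega$.

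Fix $\eps\in(0,1)$, and consider disjoint discs $B(x_i,r)$ with $x_i\in U\cap J_0$. If $q>0$, choose $A>0$ with $qA-2\ge-t$. The discs of mass less than $r^A$ contribute at most $Cr^{-t}$, and we discard them. If $q\le0$, Proposition \ref{prop lower mass} gives $A$ such that $\mu_0(B(x,s))\ge s^A$ for all $x\in J_0$ and all small $s$. Put $Q:=2^{4A/\eps}$.

For small $r$, each remaining $x_i$ is the center of a $Q$-doubling disc of some radius $r_i$, where
\[
r\le r_i\le r^{1-\eps}\quad\text{if }q>0,\qquad r^{1+\eps}\le r_i\le r\quad\text{if }q\le0 .
\]
Indeed, otherwise the mass would grow by a factor greater than $Q$ at each of at least $\frac\eps2\log_2(1/r)$ consecutive dyadic steps. Starting from at least $r^{2A}$, it would exceed $1$.

Proposition \ref{prop doubling} applied to $B(x_i,r_i)$ gives a pair $(n,w)$ with $w\in U'\cap f_{0,n}^{-1}(\mathcal Y_Q)$. For either sign of $q$, the choice of $r_i$ ensures that
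\[
\mu_0(B(x_i,r))^q\le\mu_0(B(x_i,r_i))^q\le CD_{0,n}^{-q}\le Cr^{-t-|t|\eps}D_{0,n}^{-q}|f_{0,n}'(w)|^{-t}.
\]
Since $\dist(x_i,w)\le2r^{1-\eps}$, each pair $(n,w)$ arises from at most $Cr^{-2\eps}$ indices $i$. Therefore
\[
\Theta_\omega(q,U,r)\le Cr^{-t}+Cr^{-t-(2+|t|)\eps}\sum_{n\ge1}D_{0,n}^{-q}Z_n(t,U',\mathcal Y_Q).
\]
The series converges by Theorem \ref{thm pressure}, because $p(t)<qh$. Letting $r\to0$, then $\eps\to0$, and then $t\downarrow T(q)$ gives the upper bound.

Finally, let $\alpha=h/\beta$ with $\beta\in I\setminus\{0\}$. Then
\[
\inf_q\{q\alpha+T(q)\}=\inf\{qh/\beta+t:p(t)\le qh\}=F(\beta),
\]
which equals $\dim_HK_\omega(\alpha)$ by Theorem \ref{thm main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar} Y. Arima, Multifractal analysis of the Lyapunov exponent for random graph directed Markov systems, arXiv preprint, July 2025.
\bibitem{AL} A. Avila and M. Lyubich, Lebesgue measure of Feigenbaum Julia sets, \emph{Ann. of Math.} 195 (2022), 1--88.
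\bibitem{BMS} I. Binder, N. Makarov and S. Smirnov, Harmonic measure and polynomial Julia sets, \emph{Duke Math. J.} 117 (2003), 343--365.
\bibitem{BD} J.-Y. Briend and J. Duval, Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\mathrm P^k(\mathbb C)$, \emph{Publ. Math. IH\'ES} 93 (2001), 145--159.
\bibitem{By} J. W. Byrne, \emph{Multifractal analysis of parabolic rational maps}, Ph.D. thesis, University of North Texas.
\bibitem{CLP} P. Collet, J. L. Lebowitz and A. Porzio, The dimension spectrum of some dynamical systems, \emph{J. Stat. Phys.} 47 (1987), 609--644.
\bibitem{FLM} A. Freire, A. Lopes and R. Ma\~n\'e, An invariant measure for rational maps, \emph{Bol. Soc. Brasil. Mat.} 14 (1983), 45--62.
\bibitem{GPR} K. Gelfert, F. Przytycki and M. Rams, On the Lyapunov spectrum for rational maps, \emph{Math. Ann.} 348 (2010), 965--1004.
\bibitem{GPRR} K. Gelfert, F. Przytycki, M. Rams and J. Rivera-Letelier, Lyapunov spectrum for exceptional rational maps, \emph{Ann. Acad. Sci. Fenn. Math.} 38 (2013), 631--656.
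\bibitem{GR} K. Gelfert and M. Rams, The Lyapunov spectrum of some parabolic systems, \emph{Ergodic Theory Dynam. Systems} 29 (2009), 919--940.
\bibitem{Jo} M. Jonsson, Ergodic properties of fibered rational maps, \emph{Ark. Mat.} 38 (2000), 281--317.
\bibitem{Ki} Y. Kifer, Fractal dimensions and random transformations, \emph{Trans. Amer. Math. Soc.} 348 (1996), 2003--2038.
\bibitem{LZ} K. Lech and A. Zdunik, Equilibrium measures on Julia sets of random quadratic polynomials, arXiv:2310.10382.
\bibitem{LPS} G. Levin, F. Przytycki and W. Shen, The Lyapunov exponent of holomorphic maps, \emph{Invent. Math.} 205 (2016), 363--382.
\bibitem{Lo} A. O. Lopes, The dimension spectrum of the maximal measure, \emph{SIAM J. Math. Anal.} 20 (1989), 1243--1254.
\bibitem{Ly} M. Lyubich, Entropy properties of rational endomorphisms of the Riemann sphere, \emph{Ergodic Theory Dynam. Systems} 3 (1983), 351--385.
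\bibitem{MS} N. Makarov and S. Smirnov, On ``thermodynamics'' of rational maps I. Negative spectrum, \emph{Comm. Math. Phys.} 211 (2000), 705--743.
\bibitem{MSU} V. Mayer, B. Skorulski and M. Urba\'nski, \emph{Distance expanding random mappings, thermodynamical formalism, Gibbs measures and fractal geometry}, Lecture Notes in Math. 2036, Springer, 2011.
\bibitem{PW} Y. Pesin and H. Weiss, A multifractal analysis of equilibrium measures for conformal expanding maps and Moran-like geometric constructions, \emph{J. Stat. Phys.} 86 (1997), 233--275.
\bibitem{Pr} F. Przytycki, Conical limit set and Poincar\'e exponent for iterations of rational functions, \emph{Trans. Amer. Math. Soc.} 351 (1999), 2081--2099.
\bibitem{PR} F. Przytycki and J. Rivera-Letelier, Nice inducing schemes and the thermodynamics of rational maps, \emph{Comm. Math. Phys.} 301 (2011), 661--707.
\bibitem{PRS} F. Przytycki, J. Rivera-Letelier and S. Smirnov, Equality of pressures for rational functions, \emph{Ergodic Theory Dynam. Systems} 24 (2004), 891--914.
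\bibitem{Ri} J. Rivera-Letelier, The maximal entropy measure detects non-uniform hyperbolicity, \emph{Math. Res. Lett.} 17 (2010), 851--866.
\bibitem{RU} M. Roy and M. Urba\'nski, Random graph directed Markov systems, \emph{Discrete Contin. Dyn. Syst.} 30 (2011), 261--298.
\bibitem{Ru} H. H. Rugh, On the dimensions of conformal repellers. Randomness and parameter dependency, \emph{Ann. of Math.} 168 (2008), 695--748.
\bibitem{UZ} M. Urba\'nski and A. Zdunik, Random non-hyperbolic exponential maps, arXiv:1805.08050.
\bibitem{We} H. Weiss, The Lyapunov spectrum for conformal expanding maps and Axiom-A surface diffeomorphisms, \emph{J. Stat. Phys.} 95 (1999), 615--632.
\bibitem{Yu} Z. Yuan, Multifractal analysis of random weak Gibbs measures, \emph{Discrete Contin. Dyn. Syst.} 37 (2017), 5367--5405.
\end{thebibliography}

\end{document}
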